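\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Str}{\operatorname{Str}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\RS}{\mathrm{RS}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Zeta Functions, Local Homotopy Equivalences and Cheeger--M\"uller Theorems}
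\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove relative Cheeger--M\"uller theorems for hypoelliptic complexes and for singular spaces of arbitrary depth. The first part is abstract. Twist a complex by two locally isomorphic flat bundles. We show that the ratio of the analytic torsions and the difference of the eta invariants are preserved by homotopy equivalences which are uniformly bounded at small scales. The second part applies this to Rumin complexes, in particular to that of any $(2,3,5)$ distribution, and recovers the Reidemeister torsion and the Atiyah--Patodi--Singer rho invariant. The last part treats all compact pseudomanifolds, with measurable metrics quasi-isometric to piecewise flat ones. There the relative analytic torsion equals the relative intersection torsion.
\end{abstract}

\maketitle

\section*{Introduction}

The local index formula of Connes and Moscovici \cite{CM} expresses an index through residues of zeta functions. In \cite{Rod}, Rodsphon derived a formula of this type from excision, allowing poles of any order. He tested it on two geometries, the Heisenberg calculus and manifolds with conic points. The second test produced non-local terms, and his paper ends by asking how they are related to the eta invariant. This points to the question which comes after the index problem. Residues are local. What do the \emph{finite parts} of zeta functions compute, when the operators are only hypoelliptic or when the space is singular?

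On a closed Riemannian manifold, the two basic finite parts are the eta invariant and the analytic torsion. Twist them by two unitary flat bundles of the same rank. The difference of the eta invariants is the rho invariant of \cite{APS}. The ratio of the analytic torsions is the ratio of the Reidemeister torsions, by the theorem of Cheeger and M\"uller \cite{Che79,Mul}, conjectured by Ray and Singer \cite{RS}. We prove both statements for Rumin complexes, and the second one for singular spaces of any depth. We call an invariant \emph{relative} when it is such a ratio or difference. The paper is organized as follows.

\medskip

Section 1 sets up the formalism. We consider pairs of complexes which are locally isomorphic over a compact space $X$ and depend on a scale $\e$. Cutting off their spectrum smoothly at this scale gives a truncated torsion and a truncated eta invariant. In the relative situation, these approximate the invariants defined by zeta functions up to $O(\e^\infty)$.

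Section 2 contains the abstract result. Its terms are explained in Definitions \ref{df:matched}, \ref{df:adm} and \ref{df:unif}.

\begin{thm}\label{thm:A}
Let $C$ and $C'$ be admissible families of pairs of complexes over $X$, and let $f:C\to C'$ be a matched uniform equivalence. Then $f$ preserves the relative truncated torsion metrics up to a factor $1+O(\e^\infty)$. If $f$ also preserves a Poincar\'e duality up to a matched homotopy, the relative truncated eta invariants differ by $O(\e^\infty)$.
\end{thm}

The two complexes need not belong to a common pseudodifferential calculus, and no convergence of their spectra is required. The mapping cone of $f$ has a spectral gap at scale $\e$. The logarithm of its Laplacian is therefore almost local, and its trace cannot tell two locally isomorphic bundles apart.

\medskip

Section 3 deals with the Heisenberg calculus. The analytic torsion of the Rumin complex was introduced by Rumin and Seshadri \cite{RuS} for contact manifolds. Haller \cite{Hal22} extended it to filtered manifolds whose osculating algebras have pure cohomology. These include the generic rank two distributions in dimension five, or $(2,3,5)$ distributions.

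\begin{thm}\label{thm:B}
Let $M$ be a closed filtered manifold with pure cohomology, and let $F_1,F_2$ be unitary flat bundles of the same rank. The relative analytic torsion metric of the Rumin complex is the relative Reidemeister metric. If $M$ is oriented and of odd dimension, the relative eta invariant of the middle Rumin operator is that of the odd signature operator.
\end{thm}

For contact manifolds this follows from the work of Albin and Quan \cite{AQ}; see also \cite{BHR,RuS} in dimension three. For $(2,3,5)$ distributions, the comparisons known to us concern nilmanifolds \cite{Hal22,HalNil,HalEta}. The theorem shows that these relative invariants depend neither on the metric nor on the distribution.

\medskip

Section 4 contains the main application.

\begin{thm}\label{thm:C}
Let $X$ be a compact polyhedron, and let $\Sigma$ be a closed subpolyhedron whose complement $M$ is a dense PL manifold. Let $g$ be a measurable Riemannian metric on $M$, quasi-isometric to a piecewise flat metric of $X$. Let $F_1,F_2$ be unitary flat bundles on $M$ which are isomorphic near each point of $X$. Then:
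\begin{enumerate}[label=(\roman*)]
\item the Laplacians of the twisted $L^2$ de Rham complexes have discrete spectrum;
\item the relative torsion zeta function extends meromorphically to $\C$ and is regular at $0$;
\item the relative Ray--Singer metric equals the relative intersection Reidemeister metric.
\end{enumerate}
\end{thm}

There is no restriction on the depth of the singularities, and no Witt, parity or acyclicity condition. The hypothesis on the bundles holds for any two unitary local systems of the same rank on $X$.

The problem of comparing analytic and intersection torsion goes back to Dar \cite{Dar}, following Cheeger's work on singular spaces \cite{Che80,Che83}. Ludwig \cite{Lud} proved a Cheeger--M\"uller theorem for isolated conic points. Albin, Rochon and Sher \cite{ARS} proved one for wedges of depth one, under parity and cohomological assumptions. Lesch \cite{Les} has a gluing formula for cuts which avoid the singular set. We know of no earlier theorem of this kind in higher depth, or for measurable metrics.

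Our results are relative. For the torsion of a single flat bundle on $X$, whenever it is defined, they determine the analytic side only up to a factor $c^{\operatorname{rank}F}$ with $c$ independent of $F$ (Corollary \ref{cor:abs}). We do not compute $c$. In their more special settings, the papers \cite{AQ,ARS,Lud} do describe it.

Several ingredients have a history. Approximation by fine triangulations is the method of Dodziuk--Patodi \cite{DP} and M\"uller \cite{Mul}. On flat surfaces with conic points, discrete and continuous determinants were compared in \cite{Fin,IK}. The mapping cone of the de Rham map is used in \cite{BFK}, and the complex of Section \ref{sec:eta} is modelled on a construction of Hilsum and Skandalis \cite{HS}. The metrics $g_\e$ of Section 3 are those of the sub-Riemannian limit, as in \cite{AQ,BHR}.

\section{Abstract Complexes and Relative Traces}

\subsection{Spectral complexes}

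Let $V$ be a finite dimensional complex of Hilbert spaces. The line $\lambda(V)=\bigotimes_q(\det H^q(V))^{(-1)^q}$ is identified, up to sign, with $\bigotimes_q(\det V^q)^{(-1)^q}$. This gives it a metric $\|\cdot\|$. If $|\cdot|$ is the metric given by harmonic representatives and $\Delta$ is the Laplacian, then
\begin{equation}\label{eq:fin}
\log\|\cdot\|=\log|\cdot|+\tfrac12\sum_q(-1)^q q\,\log\det{}'\Delta_q .
\end{equation}
A prime means that the kernel is omitted. The next definition allows differentials of different orders.

\begin{df}
A \emph{spectral complex} $C$ consists of:
\begin{enumerate}[label=(\roman*)]
\item a graded Hilbert space $H=H^0\oplus\dots\oplus H^n$;
\item a self-adjoint operator $L\ge0$ of degree $0$ with compact resolvent;
\item a differential $d$ of degree $1$ on each eigenspace of $L$;
\item positive integers $\kappa$ and $k_q$, such that $a_q=\kappa/k_q$ is an integer and
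\[ L=\sum_q\,(d_q^*d_q)^{a_q}+(d_qd_q^*)^{a_q}. \]
\end{enumerate}
\end{df}

The cohomology of $C$ is $\ker L$. We write $\lambda(C)$ for its determinant line and $|\cdot|$ for the Hilbert metric on it. Choose weights with $w_{q+1}=w_q+k_q$, and let $w$ act on $H^q$ by $w_q$. For the de Rham complex, $\kappa=k_q=1$ and $w_q=q$. The \emph{torsion zeta function} and the \emph{Ray--Singer metric} are
\[ Z(z)=\Str'(wL^{-z}),\qquad \log\|\cdot\|_{\RS}=\log|\cdot|-\frac{Z'(0)}{2\kappa}, \]
whenever these expressions make sense.

Suppose that $n=2m+1$ and $k_q=k_{n-1-q}$. A \emph{duality} is a self-adjoint unitary $J$ which maps $H^q$ to $H^{n-q}$ and satisfies $Jd=d^*J$. It commutes with $L$. We write $\langle u,v\rangle=(Ju,v)$, and $A^\dagger$ for the adjoint of $A$ with respect to such forms. Thus $d^\dagger=d$. The operator $B=Jd$ is self-adjoint. Its spectrum is symmetric on the orthogonal complement of $H^m$. The \emph{eta function} is $\eta(z)=\Tr'(\sgn B\,|B|^{-z})$, computed on $H^m$, and the eta invariant is $\eta(0)$. We use the convention $\sgn 0=0$.

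For $s>0$, the \emph{rescaled complex} $C_s$ is obtained by multiplying the norm of $H^q$ by $s^{w_q}$. Through $s^w$, it is isometric to $H$ with the differential $s^{k_q}d_q$ and with $L_s=s^{2\kappa}L$.

\subsection{Truncation}

Fix a smooth nondecreasing function $\chi$, with $\chi(t)=t$ on $[0,\frac12]$ and $\chi=1$ on $[2,\infty)$. Let $\Pi$ be the spectral projection of $L$ on $[0,\frac12]$. Put
\[ b_q=d_q\,\bigl(\chi(L)/L\bigr)^{1/2a_q}. \]
This is a bounded differential, equal to $d$ on $\Pi H$. Its Laplacian $\Delta_b$ is at least $\frac12$ on $(1-\Pi)H$, and is equal to $1$ where $L\ge2$.

The \emph{truncated metric} $\|\cdot\|_\chi$ on $\lambda(C)$ is the metric \eqref{eq:fin} of the finite dimensional complex $(1_{[0,2]}(L)H,b)$. Since $d$ identifies $(\ker d_q)^\perp$ with the closure of its range, we have
\begin{equation}\label{eq:trunc}
\log\|\cdot\|_\chi=\log|\cdot|+\frac1{2\kappa}\Str'\bigl(w\log\chi(L)\bigr).
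\end{equation}
In the presence of a duality, $b^\dagger=b$. The \emph{truncated eta invariant} is the trace of a finite rank operator,
\begin{equation}\label{eq:etatrunc}
\eta_\chi=\Tr\bigl(\sgn(Jb)-Jb\bigr)=\Tr_{H^m}\bigl(\sgn B\,(1-\chi(L)^{1/2a_m})\bigr).
\end{equation}

\subsection{Matched families}

Let $X$ be a compact metric space with a finite open cover $(U_i)$. A \emph{double module} is a pair of Hilbert spaces $H_1,H_2$, each carrying a spectral measure $S\mapsto1_S$ on $X$. For each $i$ we are also given a unitary $1_{U_i}H_1\simeq1_{U_i}H_2$ which intertwines the spectral measures. Nothing is required on the overlaps. The example to keep in mind is the pair of spaces of $L^2$ sections of two flat bundles of the same rank. Gradings and dualities are always assumed to commute with the $1_S$ and with these unitaries.

We consider families depending on a parameter $\e\in(0,1]$, possibly restricted to a sequence. The double modules may depend on $\e$. If other parameters are present, all estimates are uniform in them. A quantity is \emph{negligible} if it is $O(\e^N)$ for every $N$.

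\begin{df}\label{df:matched}
A family $A=(A_1,A_2)$ of operators between double modules is \emph{matched} if:
\begin{enumerate}[label=(\roman*)]
\item the norms $\|A_j\|$ are bounded;
\item for some $\alpha>0$, the norm $\|1_SA_j1_{S'}\|$ is negligible, uniformly in the Borel sets $S,S'$ at distance at least $\e^\alpha$;
\item for each compact $S\subset U_i$, the norm $\|1_SA_11_S-1_SA_21_S\|$ is negligible.
\end{enumerate}
It is \emph{small} if, in addition, the ranks of $A_1$ and $A_2$ are $O(\e^{-\nu})$ for some $\nu$.
\end{df}

From now on, the trace of a pair means the \emph{relative trace} $\Tr A_1-\Tr A_2$.

\begin{lem}\label{lem:alg}
\begin{enumerate}[label=(\alph*)]
\item Sums, products and adjoints of matched families are matched.
\item If $A$ is matched and $c_0\le A\le c_1$ for constants $c_0,c_1>0$, then $\log A$ and $A^{-1/2}$ are matched.
\item The relative trace of a small family is negligible.
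\end{enumerate}
\end{lem}

\begin{proof}
(a) For a product, insert $1_{S''}+(1-1_{S''})$ between the factors. For (ii), take for $S''$ the $\e^\alpha$-neighbourhood of $S'$, and decrease $\alpha$. For (iii), take a compact neighbourhood of $S$ in $U_i$.

(b) Put $R=1-A/c_1$, so that $\|R\|\le1-c_0/c_1$. Both functions are power series in $R$ with bounded coefficients. The sum of the terms of degree larger than $\e^{-\alpha/2}$ is negligible. Let $S_l$ be the $l\e^\alpha$-neighbourhood of a set $S$. By (ii), uniformly for $l\le\e^{-\alpha/2}$,
\[ R_j^l\,1_S=1_{S_l}R_j1_{S_{l-1}}R_j\cdots1_{S_1}R_j1_S+O(\e^\infty). \]
All the $S_l$ lie in the $\e^{\alpha/2}$-neighbourhood of $S$. This gives (ii) with a smaller exponent. If $S$ is compact in $U_i$, then for small $\e$ they lie in a fixed compact subset of $U_i$. Replacing the factors $R_1$ by $R_2$ one at a time gives (iii).

(c) Partition $X$ into finitely many Borel sets $S$, each relatively compact in some $U_i$. The operator $1_SA_11_S-1_SA_21_S$ has negligible norm and rank $O(\e^{-\nu})$. Hence its trace is negligible.
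\end{proof}

In all our examples, matched families come from the following criterion.

\begin{lem}\label{lem:crit}
Let $T=(T_1,T_2)$ be a family of self-adjoint operators on a double module. Assume the following.
\begin{enumerate}[label=(\roman*)]
\item The $T_j$ do not increase supports. Their domains have the same elements with compact support in $U_i$, and $T_1=T_2$ on these elements.
\item If $S,S'$ are at distance at least $r\le1$, there is a function $0\le\psi\le1$, equal to $1$ near $S'$ and to $0$ near $S$, which preserves $\dom T_j$ and satisfies $\|[T_j,\psi](T_j+i)^{-1}\|\le C\e/r$.
\end{enumerate}
Then $\varphi(T)$ is matched for every symbol $\varphi$ of negative order on $\R$.
\end{lem}

\begin{proof}
Fix $N$ and put $r=\e^{1/2}$. Given $S'$, choose functions $\psi_1,\dots,\psi_{N+2}$ as in (ii), supported in the $r$-neighbourhood of $S'$. We require $\psi_1=1$ near $S'$, and $\psi_{l+1}=1$ near the support of $\psi_l$. Write $R=(T_j-z)^{-1}$. We have $R\psi=\psi R+R[\psi,T_j]R$ and $\psi_{l+1}[\psi_l,T_j]=[\psi_l,T_j]$. Iterating gives
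\begin{equation}\label{eq:nest}
(1-\psi_{N+1})R1_{S'}=(1-\psi_{N+1})R[\psi_N,T_j]R\cdots[\psi_1,T_j]R1_{S'} .
\end{equation}
The norm of this operator is $O(\e^{N/2}\langle z\rangle^N|\Im z|^{-N-1})$.

Now let $S'$ be compact in $U_i$, let $\e$ be small, and put $\psi=\psi_{N+2}$. Assumption (i) gives
\[ (T_2-z)^{-1}1_{S'}-\psi(T_1-z)^{-1}1_{S'}=-(T_2-z)^{-1}[T_1,\psi](1-\psi_{N+1})(T_1-z)^{-1}1_{S'} . \]
By \eqref{eq:nest}, the right side obeys the same bound with $N+1$ in place of $N$.

Finally, use the Helffer--Sj\"ostrand formula \cite[Chapter 2]{Dav}. For each $N$, it writes $\varphi(T_j)$ as the integral of $(T_j-z)^{-1}$ against a measure for which $\langle z\rangle^N|\Im z|^{-N-1}$ is integrable. Integrating the two estimates proves the lemma.
\end{proof}

\subsection{Relative zeta functions}

Let $\mathcal C$ be the space of smooth compactly supported functions on $[0,\infty)$ which are constant on $[0,\frac14]$.

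\begin{df}\label{df:adm}
A family $C=(C_1,C_2)$ of pairs of spectral complexes on double modules, with fixed integers $\kappa$ and $k_q$, is \emph{admissible} if $\varphi(L)$ and $d\varphi(L)$ are small for every $\varphi\in\mathcal C$.
\end{df}

For a pair, we put $\lambda(C)=\lambda(C_1)\otimes\lambda(C_2)^{-1}$. The functions $Z$ and $\eta$, and the number $\eta_\chi$, are the differences of those of $C_1$ and $C_2$. The metrics on $\lambda(C)$ are given by the same formulas as before, with relative traces.

Let $\mu(t)=t\chi'(t)/\chi(t)$. This function belongs to $\mathcal C$, and $\mu(0)=1$. Define
\[ \Theta(s)=\Str\bigl(w\,\mu(L_s)\bigr),\qquad \Xi(s)=k_m\Tr_{H^m}\bigl(Jb_s\,\mu(L_s)\bigr), \]
where $b_s$ is the truncated differential of $C_s$.

\begin{prop}\label{prop:zeta}
Let $C$ be a pair of spectral complexes whose rescalings $(C_s)_{0<s\le1}$ form an admissible family. Then $Z$ extends meromorphically to $\C$ and is regular at $0$. The same holds for $\eta$ if there is a duality. Moreover, for $0<s\le1$,
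\begin{equation}\label{eq:zeta}
\log\|\cdot\|_{\RS}=\log\|\cdot\|_{\chi,C_s}-\int_0^s\Theta(u)\frac{du}u,\qquad
\eta(0)=\eta_\chi(C_s)+\int_0^s\Xi(u)\frac{du}u ,
\end{equation}
and both integrals are $O(s^\infty)$.
\end{prop}

\begin{proof}
By admissibility, the counting functions of $L$ grow polynomially. So $Z(z)$ and $\eta(z)$ converge for large $\Re z$. By Lemma \ref{lem:alg}(c), $\Theta(s)$ and $\Xi(s)$ are $O(s^\infty)$.

Let $\beta$ be the supertrace of $w$ on $\ker L$. Rescaling multiplies $|\cdot|$ by $s^\beta$. Hence \eqref{eq:trunc} and \eqref{eq:etatrunc} give
\[ s\partial_s\log\|\cdot\|_{\chi,C_s}=\Theta(s),\qquad s\partial_s\,\eta_\chi(C_s)=-\Xi(s). \]
It is therefore enough to prove \eqref{eq:zeta} for $s=1$.

For large $s$ we have $\Theta(s)=\beta$. For large $\Re z$,
\[ \int_0^\infty s^{z-1}(\Theta(s)-\beta)\,ds=M(z)\,Z(z/2\kappa),\qquad M(z)=\int_0^\infty s^{z-1}\mu(s^{2\kappa})\,ds. \]
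The left side is $-\beta/z$ plus an entire function. The function $M(z)-1/z$ is entire. It vanishes at $0$, because $\mu(t)/t$ is the derivative of $\log\chi$. Thus $Z$ is meromorphic and regular at $0$, and
\[ \frac{Z'(0)}{2\kappa}=\int_0^1\Theta\,\frac{ds}s+\int_1^\infty(\Theta-\beta)\frac{ds}s
=\int_0^1\Theta\,\frac{ds}s-\frac1{2\kappa}\Str'\bigl(w\log\chi(L)\bigr). \]
This is the first formula.

Next, $\eta_\chi(C_s)$ vanishes for large $s$. As $s\to0$ it equals $\eta_0+O(s^\infty)$, where $\eta_0=\eta_\chi(C)+\int_0^1\Xi\,ds/s$. Its Mellin transform is therefore $\eta_0/z$ plus an entire function. By \eqref{eq:etatrunc}, this transform is also equal to
\[ \eta(z/k_m)\int_0^\infty s^{z-1}\bigl(1-\chi(s^{2\kappa})^{1/2a_m}\bigr)\,ds . \]
The integral is meromorphic, with a simple pole of residue $1$ at $0$. Hence $\eta(0)=\eta_0$.
\end{proof}

\section{The comparison theorems}

\subsection{Uniform equivalences}

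Let $C$ and $C'$ be two admissible families. Their integers $\kappa,k_q$ may differ. Objects attached to $C'$ carry a prime, and $[d,\gamma]$ means $d\gamma+\gamma d$.

\begin{df}\label{df:unif}
A \emph{uniform equivalence} is a bounded family of chain maps $f=\Pi'f\Pi$, for which there are bounded families $f^-,\gamma,\gamma'$ on the complexes $\Pi H$ and $\Pi'H'$ such that $f^-:\Pi'H'\to\Pi H$ is a chain map and
\[ f^-f=1-[d,\gamma],\qquad ff^-=1-[d,\gamma']. \]
\end{df}

The families $f^-,\gamma,\gamma'$ are not required to be matched.

Fix $\theta\in\mathcal C$, equal to $1$ on $[0,\frac14]$ and supported in $[0,\frac12)$. We abbreviate $\theta(L)$ and $\theta(L')$ to $\theta$ and $\theta'$. Let $d^{-1}$ be the generalized inverse of $d$ on each eigenspace, and put $h=d^{-1}(1-\theta)$. Then $\|h\|\le2$ and $1-\theta=[d,h]$.

In the examples, $d$ is defined on a larger space $\mathcal E$, consisting of the smooth sections or of the domain of a closed operator. This space is stable under $h$, and the identities $1-\theta=[d,h]$, $\theta d=d\theta$ and $\Pi d=d\Pi$ hold on it.

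\begin{lem}\label{lem:unif}
Let $\iota:\mathcal E\to\mathcal E'$ and $\pi:\mathcal E'\to\mathcal E$ be chain maps with $\pi\iota=1-[d,\gamma_0]$ and $\iota\pi=1-[d,\gamma_0']$. Assume that the families
\[ \iota\Pi,\quad\Pi'\iota,\quad\pi\Pi',\quad\Pi\pi,\quad\Pi\gamma_0\Pi,\quad\Pi'\gamma_0'\Pi' \]
are bounded. Then $f=\theta'\iota\theta$ is a uniform equivalence, and it induces the same map as $\iota$ in cohomology.
\end{lem}

\begin{proof}
Take $f^-=\Pi\pi\Pi'$. Then
\begin{align*}
f^-f&=\Pi\pi\theta'\iota\theta=\Pi-[d,\;h\Pi+\Pi\gamma_0\theta+\Pi\pi h'\iota\theta],\\
ff^-&=\theta'\iota\theta\pi\Pi'=\Pi'-[d,\;h'\Pi'+\theta'\gamma_0'\Pi'+\theta'\iota h\pi\Pi'].
\end{align*}
Each term in the brackets is bounded by assumption. The last assertion holds because $\theta$ and $\theta'$ are homot(op)ic to the identity.
\end{proof}

We call a family of complexes \emph{uniformly contractible} if it has a bounded family of contractions $c$. We shall use three facts.

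First, the Laplacian of such a complex is uniformly bounded below, since
\[ \|v\|^2\le\|c\|\,\|v\|\,(\|dv\|+\|d^*v\|). \]

Second, suppose that $[d,c_0]=1+N$ with $N$ nilpotent. Then $N$ commutes with $d$, and $c_0(1+N)^{-1}$ is a contraction. In particular, if the differential is bounded, an extension of two uniformly contractible complexes is uniformly contractible.

Third, the cone of a uniform equivalence $\Pi H\to\Pi'H'$ is uniformly contractible. Its differential is $(x',x)\mapsto(dx'+fx,-dx)$. The operator $c_0(x',x)=(\gamma'x',f^-x'-\gamma x)$ satisfies $[d,c_0]=1+N$, with $N(x',x)=((\gamma'f-f\gamma)x,0)$.

\subsection{Torsion}

The next two theorems are the precise form of Theorem \ref{thm:A}.

\begin{thm}\label{thm:torsion}
Let $f:C\to C'$ be a matched uniform equivalence between admissible families. For nonzero $\xi\in\lambda(C)$, the number $\log\|f_*\xi\|'_\chi-\log\|\xi\|_\chi$ is negligible.
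\end{thm}

\begin{proof}
Since $f=\Pi'f\Pi$, the map $f$ intertwines $b$ and $b'$. Let $\mathcal Z$ be its cone,
\[ \mathcal Z^q=H'^q\oplus H^{q+1},\qquad b_{\mathcal Z}(x',x)=(b'x'+fx,-bx), \]
and let $\Delta_{\mathcal Z}$ be the Laplacian of $\mathcal Z$.

The complex $\mathcal Z$ is the orthogonal sum of three complexes: the cone of $\Pi H\to\Pi'H'$, and the parts $(1-\Pi)H$ and $(1-\Pi')H'$. The first is uniformly contractible. On the other two, the Laplacian is at least $\frac12$. Hence $c_0\le\Delta_{\mathcal Z}\le c_1$ for some constants $c_0,c_1>0$.

Choose $\theta_1\in\mathcal C$ equal to $1$ on $[0,2]$. Then $b\theta_1(L)$ is small, by admissibility. The operator $\Delta_{\mathcal Z}-1$ is a matrix whose entries are built from
\[ \Delta_b-1=(b\theta_1(L))^*(b\theta_1(L))+(b\theta_1(L))(b\theta_1(L))^*-\theta_1(L)^2, \]
from its analogue for $C'$, and from products of $f$, $b\theta_1(L)$, $b'\theta_1(L')$ and their adjoints. So $\Delta_{\mathcal Z}-1$ is small. By Lemma \ref{lem:alg}(b), $\log\Delta_{\mathcal Z}$ is matched. It has the same rank as $\Delta_{\mathcal Z}-1$, so it is small.

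Now consider the finite dimensional part of $\mathcal Z$ where $L,L'\le2$. Its determinant line is the tensor product of that of $1_{[0,2]}(L')H'$ and of the inverse of that of $1_{[0,2]}(L)H$. This part is acyclic, and its canonical element corresponds to $\pm f_*\xi\otimes\xi^{-1}$ \cite{KM}. On its orthogonal complement, $\Delta_{\mathcal Z}=1$. Formula \eqref{eq:fin}, applied to both members of the pair, gives
\begin{equation}\label{eq:key}
\log\|f_*\xi\|'_\chi-\log\|\xi\|_\chi=\tfrac12\sum_q(-1)^q q\,\Tr_{\mathcal Z^q}\log\Delta_{\mathcal Z}.
\end{equation}
The right side is negligible by Lemma \ref{lem:alg}(c).
\end{proof}

\subsection{Eta invariants}\label{sec:eta}

\begin{thm}\label{thm:eta}
In the situation of Theorem \ref{thm:torsion}, suppose that $C$ and $C'$ have dualities in the same odd dimension. Suppose also that
\[ f^\dagger f-\theta^2=[d,y] \]
for a matched family $y=\Pi y\Pi=y^\dagger$. Then $\eta_\chi(C')-\eta_\chi(C)$ is negligible.
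\end{thm}

\begin{proof}
We forget the gradings. Let $W=H'\oplus H$, with $b_W=b'\oplus b$ and $J_W=J'\oplus(-J)$. Let $j=(f,\theta):H\to W$, so that $j^\dagger j=[b,y]$. On $Y=H\oplus W\oplus H$, put
\[ b_Y(x,v,u)=(-bx,\;b_Wv+jx,\;-bu+j^\dagger v+yx),\qquad J_Y(x,v,u)=(Ju,J_Wv,Jx). \]
Then $b_Y^2=0$. The operator $B_Y=J_Yb_Y$ is self-adjoint, because its quadratic form is real:
\[ Q(x,v,u)=\langle b_Wv,v\rangle+2\Re\langle jx,v\rangle-2\Re\langle bx,u\rangle+\langle yx,x\rangle . \]

\emph{Locality.} Where $L,L'>\frac12$, the differential $b_Y$ is diagonal, and its Laplacian $\Delta_Y$ is at least $\frac12$. Consider the part where $L,L'\le\frac12$. The vectors with $x=0$ and $v\in H'$ form a subcomplex, which is the cone of $f^\dagger$. The quotient is the cone of $\theta:\Pi H\to\Pi H$. Both maps are uniform equivalences, so this part is uniformly contractible. Hence $c_0\le\Delta_Y\le c_1$.

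As in the previous proof, $\Delta_Y-1$ is small. We have $B_Y^2=b_Y^*b_Y$, and therefore $\sgn B_Y=B_Y\Delta_Y^{-1/2}$. It follows that
\[ A:=\sgn B_Y-B_Y=B_Y\theta_1\,(\Delta_Y^{-1/2}-1) \]
is small. Here $\theta_1$ acts diagonally, by $\theta_1(L)$ and $\theta_1(L')$.

\emph{Signature.} The operator $A$ is supported in the finite dimensional part where $L,L'\le2$. We now work in this part. The signature of a Hermitian form is unchanged by restriction to the orthogonal of an isotropic subspace. We use this twice.

The vectors $(0,0,u)$ form an isotropic subspace, whose orthogonal is $\{bx=0\}$. On that subspace, $Q$ does not depend on $u$.

Next, the vectors with $x=0$ and $b_Wv=0$ form an isotropic subspace. Its orthogonal is defined by the condition that $jx$ be exact. Since $j$ is injective in cohomology, this means that $x=bx_0$. For such $x$,
\[ \langle b_Wjx_0,jx_0\rangle=\langle j^\dagger jbx_0,x_0\rangle=\langle ybx_0,bx_0\rangle, \]
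and hence $Q=\langle b_W(v+jx_0),v+jx_0\rangle$. Therefore $\sign B_Y=\sign J_Wb_W$.

The diagonal blocks of $B_Y$ are $Jy$, $J_Wb_W$ and $0$. By \eqref{eq:etatrunc},
\[ \Tr A=\eta_\chi(C')-\eta_\chi(C)-\Tr(Jy). \]
Both $A$ and $Jy$ are small, and Lemma \ref{lem:alg}(c) completes the proof.
\end{proof}

\section{Rumin complexes}

\subsection{General context}

Let $M$ be a closed manifold of dimension $n$. Suppose given subbundles $H^1\subset\dots\subset H^\ell=TM$ with $[\Gamma H^i,\Gamma H^j]\subset\Gamma H^{i+j}$. In the Heisenberg calculus, a section of $H^j$ has order at most $j$. Choose a splitting $TM=\bigoplus T_j$ of the filtration, and a metric $g=\bigoplus g_j$. Give $T_j^*$ the weight $j$, and let $\mathsf w$ be the resulting weight operator on forms.

Let $F$ be a unitary flat bundle. The de Rham differential on $\Omega(M;F)$ decomposes as
\[ d=\partial_0+\partial_+,\qquad \partial_+=\sum_{j\ge1}\partial_j , \]
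where $\partial_j$ raises the weight by $j$ and has Heisenberg order at most $j$. The term $\partial_0$ is the Chevalley--Eilenberg differential of the osculating Lie algebras.

Following \cite{Hal22}, we say that $M$ has \emph{pure cohomology} if the cohomology of $\partial_0$ has constant dimension in each degree $q$ and is concentrated in a single weight $w_q$. The weights are then strictly increasing.

\begin{ex}
Contact manifolds have pure cohomology. The numbers $k_q=w_{q+1}-w_q$ are equal to $1$, except the middle one, which is $2$. A $(2,3,5)$ distribution also has pure cohomology, with $(k_q)=(1,3,2,3,1)$.
\end{ex}

Let $E$ be the bundle of $\partial_0$-harmonic forms. Denote by $i$ and $p$ its inclusion and its orthogonal projection, and by $G$ the generalized inverse of $\partial_0$. Lemma \ref{lem:hpl}, applied to the perturbation $\partial_+$, gives differential operators
\[ \iota=(1+G\partial_+)^{-1}i,\quad \pi=p(1+\partial_+G)^{-1},\quad \gamma_0'=(1+G\partial_+)^{-1}G,\quad D=p\,\partial_+\iota . \]
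They satisfy $\pi\iota=1$ and $\iota\pi=1-[d,\gamma_0']$. The complex $(\Gamma(E\otimes F),D)$ is the \emph{Rumin complex} \cite{Rum}. The map $\iota$ identifies its cohomology with $H^*(M;F)$.

Choose a common multiple $\kappa$ of the $k_q$, and form $L=\sum(D_q^*D_q)^{a_q}+(D_qD_q^*)^{a_q}$. We need the following known facts.

\begin{thm}[\cite{Rum,DH22,DH20}, see also \cite{Hal22}]\label{thm:DH}
The operator $L$ is a Rockland operator of Heisenberg order $2\kappa$. It is essentially self-adjoint, with compact resolvent and smooth eigenvectors, and its counting function grows polynomially. Its kernel is isomorphic to the cohomology of $D$. If $P$ is a differential operator of Heisenberg order at most $j$, then $P(1+L)^{-j/2\kappa}$ is bounded.
\end{thm}

The Rumin complex is thus a spectral complex. Its Ray--Singer metric is the analytic torsion of \cite{RuS,Hal22}.

Suppose that $M$ is oriented and $n=2m+1$. On $q$-forms put $J=c_q*$, where $c_m=i^{m+1}$ and $c_{q+1}=(-1)^{q+1}c_q$. This is a duality for the de Rham complex. With a suitable choice of orientation, its eta invariant is that of the odd signature operator \cite{APS}.

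The operator $J$ sends the weight $a$ to the weight $w_n-a$. So the relation $d^\dagger=d$ gives $\partial_j^\dagger=\partial_j$ for each $j$. Hence $J$ preserves $E$, and $G^\dagger=G$. It follows that
\begin{equation}\label{eq:dual}
\iota^\dagger=\pi,\qquad D^\dagger=D .
\end{equation}
So $J$ is also a duality for the Rumin complex. We call $JD_m$ the \emph{middle Rumin operator}.

\subsection{Uniform estimates}

Let $F_1,F_2$ be unitary flat bundles of the same rank. Cover $X=M$ by finitely many balls, and identify $F_1$ with $F_2$ on each of them. Distances are measured with the fixed metric $g$.

Let $C_\e$ be the rescaling of the pair of Rumin complexes. Let $C'_\e$ be the pair of de Rham complexes, in which the norm of the forms of weight $a$ is multiplied by $\e^a$. Up to a constant factor, this is the $L^2$ norm of the metric
\[ g_\e=\bigoplus\e^{-2j}g_j . \]

Conjugating by $\e^{\mathsf w}$, we may work in fixed Hilbert spaces. Let $\mathcal R$ be the space of finite sums $\sum_j\e^jP_j$, where $P_j$ is a differential operator of Heisenberg order at most $j$, twisted by $F_1$ and $F_2$. It is stable under products and adjoints. After conjugation, $d$ becomes $d_\e=\sum\e^j\partial_j$. Consequently $\iota,\pi,\gamma_0'$ and $D$ also become elements of $\mathcal R$. The operator $J$ and the relations \eqref{eq:dual} are unchanged.

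\begin{lem}\label{lem:rumin}
Let $P\in\mathcal R$ and $\varphi\in C_c^\infty(\R)$. The families $P\varphi(L_\e)$ and $P\varphi(L'_\e)$ are small. The families $P\Pi$ and $P\Pi'$ are bounded, and $h'$ is matched. Moreover the rescalings $(C'_\e)_s$, for $0<s,\e\le1$, form an admissible family with respect to the parameter $s\e$.
\end{lem}

\begin{proof}
We first prove that for each $P\in\mathcal R$ there is an $N$ such that, uniformly in $\e$,
\begin{equation}\label{eq:bern}
\|Pu\|\le C\|(1+L_\e)^Nu\|,\qquad \|Pu\|\le C\|(1+L'_\e)^Nu\| .
\end{equation}
The first estimate follows from Theorem \ref{thm:DH}, because $\e^{2\kappa}(1+L)\le1+L_\e$. More precisely, $N=1$ is enough when $P=\e^jP_j$ with $j\le2\kappa$.

For the second, take a local orthonormal frame $(X_a)$, with $X_a$ a section of $T_{j_a}$, and put $Y_a=\e^{j_a}X_a$. Locally, the elements of $\mathcal R$ are polynomials in $\e$, the $Y_a$ and smooth functions. The brackets $[Y_a,Y_b]$ are combinations of the $Y_c$, with coefficients polynomial in $\e$. The operator $T_\e=d_\e+d_\e^*$ is equal to $\sum c(X_a)Y_a$ plus a term of order zero which is polynomial in $\e$. Here $c$ is Clifford multiplication. Integration by parts gives
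\begin{equation}\label{eq:gard}
\sum_a\|Y_au\|^2\le C(\|T_\e u\|^2+\|u\|^2).
\end{equation}
Apply this to $Y_{a_1}\cdots Y_{a_l}u$ and commute $T_\e$ with these derivatives. Induction on $l$ gives the second estimate in \eqref{eq:bern}. In particular, $P\Pi$ and $P\Pi'$ are bounded.

The rank of $\varphi(L_\e)$ is polynomial in $\e^{-1}$ by Theorem \ref{thm:DH}. By \eqref{eq:gard}, we have $\|u\|_{H^1}\le C\e^{-\ell}s^{-1}\|u\|$ on the range of $\varphi(s^2L'_\e)$. So the rank of this operator is polynomial in $(s\e)^{-1}$.

We now use smooth cut-off functions with $|\nabla^l\psi|\le C_lr^{-l}$. Then $\|[sT_\e,\psi]\|\le Cs\e/r$. For $r\ge\e$, the commutator $[L_\e,\psi]$ is a finite sum of products of a function of size $O(\e/r)$ with an operator $\e^jP_j$, where $j\le2\kappa$. Only this range of $r$ occurs in the proof of Lemma \ref{lem:crit}. So that lemma applies to $L_\e$, and also to $sT_\e$ with the parameter $s\e$.

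The operators $sd_\e\varphi(s^2L'_\e)$ and $h'$ are homogeneous components of functions of $sT_\e$ and $T_\e$ respectively. For $h'$, the function is the symbol $(1-\theta(t^2))/t$. This proves the last two assertions.

It remains to insert $P$. Let $A$ be $\varphi(L_\e)$ or $\varphi(L'_\e)$. Let $\psi$ be a cut-off function at scale $\e^{1/2}$, equal to $1$ near $S$. For a unit vector $u$, put
\[ v=\psi A_j1_{S'}u\quad\text{or}\quad v=\psi(A_1-A_2)1_Su, \]
according as we check (ii) or (iii) in Definition \ref{df:matched}. After decreasing $\alpha$ if necessary, $\|v\|$ is negligible. By \eqref{eq:bern}, $\|P^*Pv\|$ is bounded. Hence $\|Pv\|^2\le\|P^*Pv\|\,\|v\|$ is negligible. Since $P$ is local, $PA$ is matched.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

By Lemma \ref{lem:rumin}, the families $C_\e$ and $C'_\e$ are admissible, and $f=\theta'\iota\theta$ is matched. By Lemma \ref{lem:unif}, $f$ is a uniform equivalence. Theorem \ref{thm:torsion} shows that the truncated metrics of $C_\e$ and $C'_\e$ agree up to a factor $1+O(\e^\infty)$, under the identification $\iota_*$.

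By Proposition \ref{prop:zeta}, the first of these metrics tends to the relative Ray--Singer metric of the Rumin complex.

For the second, apply \eqref{eq:zeta} to $C'_\e$ with $s=1$. By the last assertion of Lemma \ref{lem:rumin}, the function $\Theta(u)$ is $O((u\e)^\infty)$. So the truncated metric is the relative Ray--Singer metric of $(M,g_\e)$, up to a factor $1+O(\e^\infty)$. The constant factor in the norms has no effect, because the two Euler characteristics are equal. Finally, the relative Ray--Singer metric of $(M,g_\e)$ is the relative Reidemeister metric for every $\e$, by \cite{Che79,Mul} or by Theorem \ref{thm:C}. Letting $\e\to0$ proves the first assertion.

For the second assertion, \eqref{eq:dual} gives $f^\dagger=\theta\pi\theta'$. Put $h''=h'(1+\theta')$. This family is matched, and it satisfies $h''^\dagger=h''$ and $1-\theta'^2=[d,h'']$. Since $\pi\iota=1$,
\[ f^\dagger f-\theta^2=[d,y],\qquad y=-\theta\pi\,h''\,\iota\theta . \]
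The family $y$ is matched, and $y=\Pi y\Pi=y^\dagger$. By Theorem \ref{thm:eta} and \eqref{eq:zeta}, the relative eta invariant of the Rumin complex differs from that of $(M,g_\e)$ by $O(\e^\infty)$. The latter does not depend on the Riemannian metric \cite[Theorem 2.4]{APS}. Hence the two are equal. \qed

\section{Singular spaces}

\subsection{The $L^2$ complex}

Let $(X,\Sigma)$ and $M=X\smallsetminus\Sigma$ be as in Theorem \ref{thm:C}, and let $n=\dim M$. Fix a triangulation $K$ of $X$ in which $\Sigma$ is a subcomplex. Realize $K$ as a subcomplex of the standard simplex of $\R^v$, and let $g_0$ be the induced piecewise flat metric. We assume that $c^{-1}g_0\le g\le c\,g_0$ almost everywhere. This condition does not depend on $K$.

\begin{ex}
The setting includes all piecewise flat pseudomanifolds, and the quasi-isometric metrics considered in \cite{Che80}. It includes the manifolds with conic points of \cite{Rod}: triangulate the manifold with boundary, then attach the cone. It also includes closed manifolds with bounded measurable metrics. If $\Sigma$ is the boundary of a manifold, one obtains absolute boundary conditions.
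\end{ex}

Let $F$ be a unitary flat bundle on $M$, and let $U\subset X$ be open. We denote by $\Omega(U;F)$ the complex of $F$-valued forms on $U\cap M$ which are square integrable, together with their distributional differential. It is a Hilbert complex in the sense of \cite{BL}. It is invariant under bi-Lipschitz maps \cite{Tel}, and stable under multiplication by Lipschitz functions on $X$.

For $U=X$, we form the self-adjoint operator $T=d+d^*$, where $d^*$ is the Hilbert space adjoint. The Laplacian is $L=T^2$.

Let $\mathcal L_F$ be the complex of sheaves on $X$ associated with $U\mapsto\Omega(U;F)$. These sheaves are fine. We write $\St\sigma$ for the open star of a simplex $\sigma$. The next result is Cheeger's Poincar\'e lemma \cite{Che80}. A proof with coefficients is given in Appendix \ref{app:cone}.

\begin{lem}\label{lem:cone}
Let $\sigma$ be a simplex of any triangulation of $(X,\Sigma)$. The cohomology of $\Omega(\St\sigma;F)$ is finite dimensional. It maps isomorphically onto the cohomology of the stalk of $\mathcal L_F$ at each interior point of $\sigma$.
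\end{lem}

Thus $\mathcal L_F$ is constructible. Its cohomology on $\St\sigma$ is that of the same stalks \cite[Proposition 8.1.4]{KS}. So the inclusion $\Omega(\St\sigma;F)\to\mathcal L_F(\St\sigma)$ is a quasi-isomorphism. When $\Sigma$ has codimension at least two, $\mathcal L_F$ is a middle perversity intersection complex \cite{Che80,CGM}.

\subsection{The Reidemeister metric}

For an open set $U$ which is a union of open simplices, let $\lambda(U;F)$ be the determinant of $H^*(U;\mathcal L_F)$. The \v Cech complex of the cover by the stars of the vertices is $\bigoplus_\sigma\mathcal L_F(\St\sigma)[-\dim\sigma]$. Filtering it by $\dim\sigma$ gives an isomorphism \cite{KM}, defined up to sign,
\begin{equation}\label{eq:reid}
\lambda(X;F)\simeq\bigotimes_{\sigma\in K}\lambda(\St\sigma;F)^{(-1)^{\dim\sigma}} .
\end{equation}

Let $F_1,F_2$ be as in Theorem \ref{thm:C}; isomorphisms are understood to be flat and unitary. Put $\lambda(U)=\lambda(U;F_1)\otimes\lambda(U;F_2)^{-1}$. If $F_1\simeq F_2$ on $U\cap M$, an isomorphism trivializes $\lambda(U)$, and so gives it a metric. This metric does not depend on the isomorphism. Indeed the automorphism group of $F_1$ on $U\cap M$ is compact, so it acts on $\lambda(U;F_1)$ by a character of modulus one.

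This applies to $U=\St\sigma$, because a local isomorphism at an interior point of $\sigma$ extends radially to the star.

\begin{df}
The \emph{relative intersection Reidemeister metric} on $\lambda(X)$ is the product of these metrics under \eqref{eq:reid}.
\end{df}

When $\Sigma=\emptyset$, this is the usual relative Reidemeister metric. In general it is a sheaf-theoretic form of the intersection torsion of \cite{Dar}.

\begin{lem}\label{lem:subdiv}
This metric is unchanged when $K$ is replaced by a subdivision $K'$.
\end{lem}

\begin{proof}
Consider the double \v Cech complex
\[ \bigoplus_{\sigma\in K,\ \tau\in K'}\mathcal L_F(\St\sigma\cap\St\tau)[-\dim\sigma-\dim\tau]. \]
Each summand has finite dimensional cohomology, by constructibility. We may filter first by $\dim\sigma$ and then by $\dim\tau$, or in the opposite order. Up to sign, both orders give the same isomorphism \cite{KM}
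\[ \lambda(X)\simeq\bigotimes_{\sigma,\tau}\lambda(\St\sigma\cap\St\tau)^{(-1)^{\dim\sigma+\dim\tau}} . \]
The first order factors through \eqref{eq:reid} for $K$, followed by the isomorphisms
\[ \lambda(\St\sigma)\simeq\bigotimes_\tau\lambda(\St\sigma\cap\St\tau)^{(-1)^{\dim\tau}} . \]
These are isometries, because they commute with an isomorphism $F_1\simeq F_2$ on $\St\sigma\cap M$. The same argument applies to the second order and to $K'$.
\end{proof}

\subsection{A finite model at scale $\e$}

Let $N$ be a positive integer and $\e=1/N$. Cut the dilated polyhedron $NX\subset\R^v$ by the hyperplanes
\[ x_i+x_{i+1}+\dots+x_j\in\Z\qquad(i\le j). \]
This gives the standard edgewise subdivision $K_N$ of $K$. It has $O(N^n)$ simplices, of diameter $O(\e)$ in $X$. The valence of its vertices is bounded, and its barycentric coordinates $\phi_a$ satisfy $|d\phi_a|=O(N)$.

\begin{lem}\label{lem:types}
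As $N$ and $\tau\in K_N$ vary, the stars $\St\tau\cap M$, with the metric $N^2g_0$ and the bundle $F$, fall into finitely many isomorphism classes.
\end{lem}

\begin{proof}
Let $\sigma$ be the smallest simplex of $K$ which contains $\tau$. The arrangement of hyperplanes is invariant under $\Z^v$. So the simplices $\tau$ with a given $\sigma$ form finitely many classes modulo integer translations supported on the vertices of $\sigma$, even when $N$ varies.

Suppose that $\tau'=\tau+a$ for such a translation. The coordinates indexed by $\sigma$ are positive on both open stars, and $a$ does not change the other coordinates. So the translation maps $\St\tau$ isometrically onto $\St\tau'$. For $x\in\St\tau$, the radial projection to $X$ of the path $x+ta$, $0\le t\le1$, stays in one open simplex of $K$. Hence the translation preserves $\Sigma$, and parallel transport along these paths lifts it to $F$.
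\end{proof}

From now on, the norm of $q$-forms is multiplied by $\e^q$. Then $\Omega(X;F)$ becomes the rescaled complex $C_\e$.

We cover $X$ by finitely many open sets $U_i$, such that $F_1\simeq F_2$ over a neighbourhood of each $\overline{U_i}$. Distances are those of $\R^v$.

\begin{prop}\label{prop:model}
For $F=F_1,F_2$ there is a complex $V_\e$ of dimension $O(\e^{-n})$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item There are chain maps $\iota:\Omega(X;F)\to V_\e$ and $\pi:V_\e\to\Omega(X;F)$, and operators $\gamma_0,\gamma_0'$, such that $\pi\iota=1-[d,\gamma_0]$ and $\iota\pi=1-[d,\gamma_0']$. These four operators are uniformly bounded for the $L^2$ norms.
\item The two complexes $V_\e$ form a double module. Their differential and the map $\iota$ are matched, and their Laplacian is at most $\frac14$.
\item Under $\iota_*$, the relative metric \eqref{eq:fin} of $V_\e$ is the relative intersection Reidemeister metric.
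\end{enumerate}
\end{prop}

\begin{proof}
Consider the alternating \v Cech complex
\[ \check C=\bigoplus_{\tau\in K_N}\Omega(\St\tau;F)[-\dim\tau],\qquad\text{with differential }\delta+(-1)^{\dim\tau}d . \]
The operator $\delta$ is uniformly bounded, and so is the restriction map $\rho:\Omega(X;F)\to\check C$.

\emph{First step.} The cone of $\rho$ is the augmented \v Cech complex. On it, put
\[ (c_0\omega)_{a_0\dots a_{l-1}}=\sum_a\phi_a\,\omega_{a\,a_0\dots a_{l-1}} , \]
where the terms are extended by zero. This operator preserves the domain of $d$, as one sees by approximating $\phi_a$ by $(\phi_a-t)_+$. It satisfies $[\delta,c_0]=1$.

Hence $[\delta\pm d,c_0]=1+N_0$, where $N_0$ is given by exterior multiplication by the forms $\pm d\phi_a$. The operator $N_0$ is nilpotent and preserves domains. It is uniformly bounded, because $\e|d\phi_a|=O(1)$. So $c_0(1+N_0)^{-1}$ is a uniformly bounded contraction of the cone. Its matrix entries provide a homotopy inverse of $\rho$ and the two homotopies, all uniformly bounded.

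\emph{Second step.} By Lemma \ref{lem:cone}, the complex $\Omega(\St\tau;F)$ has finite dimensional cohomology. So its differential has closed range \cite{BL}. Let $\mathcal H_\tau$ be its space of harmonic forms for the metric $g$. Let $p_\tau$ be the projection onto $\mathcal H_\tau$, and $G_\tau$ the generalized inverse of $d$.

The norm of $G_\tau$ is the best constant in the inequality $\operatorname{dist}(\omega,\ker d)\le C\|d\omega\|$. Replacing $g$ by $g_0$ changes it by a bounded factor. By Lemma \ref{lem:types}, the norms $\|G_\tau\|$ and the dimensions of the $\mathcal H_\tau$ are therefore uniformly bounded. Put
\[ V_\e=\bigoplus_\tau\mathcal H_\tau[-\dim\tau],\qquad p=\bigoplus p_\tau,\qquad G=\bigoplus(-1)^{\dim\tau}G_\tau . \]
Apply Lemma \ref{lem:hpl} with the perturbation $\delta$. Since $(G\delta)^{n+1}=0$, we obtain a uniformly bounded differential on $V_\e$. We also obtain a homotopy equivalence $p(1+\delta G)^{-1}:\check C\to V_\e$, whose inverse and homotopy are uniformly bounded. Setting $\iota=p(1+\delta G)^{-1}\rho$ proves (a).

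Multiply the norm of $V_\e^q$ by $c^q$, for a small constant $c$. The Laplacian is then at most $\frac14$, and (a) still holds. Place $\mathcal H_\tau$ at the barycentre of $\tau$. The differential of $V_\e$ and the map $\iota$ move supports by $O(\e)$. They are built canonically from the stars within that distance. Hence they commute with the local isomorphisms $F_1\simeq F_2$ over compact subsets of $U_i$, once $\e$ is small. This proves (b).

The map $\check C\to V_\e$ preserves the filtration by $\dim\tau$, and it induces $p_\tau$ on the graded pieces. So the isomorphism
\[ \lambda(X;F)\simeq\bigotimes_\tau(\det\mathcal H_\tau)^{(-1)^{\dim\tau}} \]
given by $\iota_*$ is \eqref{eq:reid} for $K_N$. An isomorphism $F_1\simeq F_2$ on $\St\tau\cap M$ induces an isometry between the two spaces $\mathcal H_\tau$. Assertion (c) now follows from Lemma \ref{lem:subdiv}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

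Let $u\in\dom T$ satisfy $\iota u=0$. Then $u=d\gamma_0u+\gamma_0du$. In the unscaled norms we have $\|\gamma_0\|=O(\e)$, and therefore $\|u\|\le C\e\|Tu\|$. So the spectral subspace of $|T|$ for the interval $[0,1/2C\e]$ injects into $V_\e$. Its dimension is thus $O(\e^{-n})$. This proves (i), with a polynomial bound on the counting function. In particular $\Omega(X;F)$ is a spectral complex, with $\kappa=k_q=1$.

A Lipschitz function $\psi$ preserves $\dom d$, and $[d,\psi]=d\psi\wedge$. By duality it preserves $\dom d^*$, and $\|[sT,\psi]\|\le Cs\operatorname{Lip}(\psi)$. The operator $d$ and its domain are local, and by duality so are $d^*$ and its domain. Hence Lemma \ref{lem:crit} applies to $sT$. Since $sd\,\varphi(s^2L)$ is a homogeneous component of $sT\varphi(s^2T^2)$, the family $(C_s)$ is admissible. Proposition \ref{prop:zeta} gives (ii).

The Laplacian of $V_\e$ is at most $\frac14$. So every $\varphi\in\mathcal C$ acts on $V_\e$ as a scalar, and this family is admissible by Proposition \ref{prop:model}(b). Its truncated metric is the metric \eqref{eq:fin}. By Proposition \ref{prop:model}(c), this is the relative intersection Reidemeister metric, for every $\e$.

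The family $f=\iota\theta$ is matched, and it is a uniform equivalence by Lemma \ref{lem:unif}. By Theorem \ref{thm:torsion}, the truncated metric of $C_\e$ is the Reidemeister metric up to a factor $1+O(\e^\infty)$. By Proposition \ref{prop:zeta}, it tends to the relative Ray--Singer metric as $\e\to0$. This proves (iii). \qed

\subsection{Consequences}

The relative Ray--Singer metric does not depend on $g$. It is a combinatorial invariant of $(X,\Sigma,F_1,F_2)$. When both complexes are acyclic, Theorem \ref{thm:C} computes the ratio of the two alternating products of zeta determinants from the finite complex of local cohomology groups.

To state an absolute version, let $F$ be a unitary local system of rank $r$ on all of $X$. Fix metrics on the lines $\lambda(\St\sigma;\C)$. They induce metrics on the lines $\lambda(\St\sigma;F)$, and so, by \eqref{eq:reid}, a metric $\|\cdot\|_{\mathrm{IR}}$ on $\lambda(X;F)$.

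\begin{cor}\label{cor:abs}
Suppose that the torsion zeta function of $(X,g)$ with trivial coefficients extends meromorphically to $\C$, with poles of any order. Then so does that of every $F$. Define $Z'(0)$ as the coefficient of $z$ in the Laurent expansion at $0$. There is a constant $c>0$, independent of $F$, such that
\[ \|\cdot\|_{\RS}=c^{\operatorname{rank}F}\,\|\cdot\|_{\mathrm{IR}}\qquad\text{on }\lambda(X;F). \]
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:C} to $F_1=F$ and $F_2=\C^r$. Take for $c$ the ratio of the two metrics for the trivial line bundle.
\end{proof}

Multiple poles of the kind discussed in \cite{Rod} therefore do not affect the comparison. The polar part of $Z$ at $0$ depends on $F$ only through its rank. All the remaining dependence of the metric on $F$ is combinatorial.

\appendix

\section{The perturbation lemma}

We use the following standard result in Sections 3 and 4; see for instance \cite{Cra}.

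\begin{lem}\label{lem:hpl}
Let $(E,d_0)$ be a complex and $E_0$ a graded space. Let $i:E_0\to E$ and $p:E\to E_0$ be of degree $0$, and let $G:E\to E$ be of degree $-1$. Assume that
\[ d_0i=0,\quad pd_0=0,\quad pi=1,\quad 1-ip=[d_0,G],\quad Gi=0,\quad pG=0,\quad G^2=0 . \]
Let $\delta$ be of degree $1$, with $(d_0+\delta)^2=0$ and $G\delta$ nilpotent. Put
\[ i'=(1+G\delta)^{-1}i,\qquad p'=p(1+\delta G)^{-1},\qquad G'=(1+G\delta)^{-1}G,\qquad D=p\,\delta\,i' . \]
Then $D^2=0$, and $i',p'$ are chain maps between $(E_0,D)$ and $(E,d_0+\delta)$. They satisfy $p'i'=1$ and $i'p'=1-[d_0+\delta,G']$.
\end{lem}

\section{Proof of Lemma \ref{lem:cone}}\label{app:cone}

We argue by induction on $n$, the case $n=0$ being trivial. The first step in the proof of Proposition \ref{prop:model} does not use the lemma. It shows that $\Omega(X;F)$ is quasi-isomorphic to the \v Cech complex of the stars. So the lemma in a given dimension implies that $\Omega(X;F)$ has finite dimensional cohomology in that dimension.

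Let $x$ be an interior point of $\sigma$. The star $\St\sigma$ is the open cone with vertex $x$ over $\Lambda=\partial\sigma*\operatorname{Lk}\sigma$. Its images under the homotheties centred at $x$ form a basis of neighbourhoods of $x$. It is enough to show that the cohomology is finite dimensional, and that restriction to these smaller cones is a quasi-isomorphism.

If $\sigma\not\subset\Sigma$, the cone is bi-Lipschitz equivalent to a Euclidean ball, compatibly with the homotheties. The claim is then the usual $L^2$ Poincar\'e lemma.

If $\sigma\subset\Sigma$, then $\St\sigma\cap M=(0,1)\times(\Lambda\smallsetminus\Sigma')$, where $(\Lambda,\Sigma')$ is a pair of the same kind in dimension $n-1$. The bundle $F$ is pulled back from $\Lambda\smallsetminus\Sigma'$. Up to quasi-isometry, the metric is $dr^2+r^2g_\Lambda$. By induction, the complex of $\Lambda$ has finite dimensional cohomology. So it has a harmonic projection $p$ and a bounded homotopy $G$, with $1-p=[d_\Lambda,G]$.

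Write a form on the cone as $\alpha(r)+dr\wedge\beta(r)$. The squared norm of a component of degree $j$ along $\Lambda$ is integrated against $r^{n-1-2j}dr$. Extend $p$ componentwise, and put
\[ G(\alpha+dr\wedge\beta)=G\alpha-dr\wedge G\beta . \]
Since $G$ lowers $j$ and $r\le1$, this operator is bounded.

After mollification in $r$, the forms $\alpha(r)$ and $\beta(r)$ belong to $\dom d_\Lambda$. The identities $pd=dp$ and $1-p=[d,G]$ then hold for each $r$. Passing to the limit, they hold on $\Omega(\St\sigma;F)$.

So the cohomology is that of the forms with harmonic values. This subcomplex is the sum over $j$ of the harmonic $j$-forms of $\Lambda$, tensored with
\[ \partial_r:L^2((0,1),r^adr)\longrightarrow L^2((0,1),r^adr),\qquad a=n-1-2j, \]
taken on its maximal domain. By the Cauchy--Schwarz inequality, a bounded right inverse of $\partial_r$ is $\int_0^r$ if $a<1$, and $\int_1^r$ if $a\ge1$. The kernel consists of the constants if $a>-1$, and is zero otherwise.

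The cohomology of the cone in degree $j$ is therefore that of $\Lambda$ for $j<n/2$, and is zero for $j\ge n/2$. This description is unchanged by restriction to a smaller cone. \qed

\end{document}
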